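\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
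\title[Pseudoconcave ends in complete manifolds]{Compactification of pseudoconcave ends lying in complete manifolds and the theorem of Burns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A strongly pseudoconcave end of complex dimension two can be filled in if and only if one of its strips embeds in a complete K\"ahler manifold. It is even enough that a strip maps generically injectively to a complete Hermitian manifold with $\ddb\om\leqslant0$. This contains the theorem of Marinescu and Dinh on hyperconcave ends. It follows that a compact strongly pseudoconvex CR three-manifold in projective space embeds in affine space, and that Burns' theorem on ball quotients holds in dimension two.
\end{abstract}
\maketitle

\section{Introduction}

We use the terminology of Marinescu and Dinh \cite{MD}.

\begin{defn}
A \emph{strongly pseudoconcave end} is a complex manifold $X$, $\dim X\geqslant2$, with a proper smooth function $\varphi:X\to(c,a)$ that is strictly plurisubharmonic on $\{\varphi<b\}$, where $-\infty\leqslant c<b\leqslant a\leqslant+\infty$. It is \emph{hyperconcave} if $c=-\infty$. We write $X_d=\{\varphi<d\}$ and $X_e^d=\{e<\varphi<d\}$, and call $X_e^d$ a \emph{strip} if $c<e<d<b$.

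A \emph{completion} of $X$ is a complex space $\widehat X$ containing $X$ as an open subset, such that for all $d\in(c,a)$ the set $(\widehat X\sm X)\cup X_d$ is open and the set $(\widehat X\sm X)\cup\{\varphi\leqslant d\}$ is compact. If a completion exists, $X$ can be \emph{compactified}, or \emph{filled in}.
\end{defn}

In dimension at least three a completion always exists, by Rossi \cite{Ro} and Andreotti--Siu \cite{AS}. The same papers contain counterexamples in dimension two. The main theorem of \cite{MD} states that hyperconcave ends can be compactified in dimension two as well.

Several other criteria are known. Marinescu and Yeganefar \cite{MY} replaced hyperconcavity by the existence of a complete Hermitian metric whose $\db$-Laplacian is Fredholm on $(0,1)$-forms. Brumberg and Leiterer \cite{BL} proved, for $b=a$, that a completion exists exactly when $H^1(X,\mathcal O)$ is Hausdorff. Sarkis \cite{Sa} showed that a compact strongly pseudoconvex CR submanifold of a disc-convex K\"ahler manifold embeds in some $\C^N$, provided it has a non-constant CR function. Each of these criteria assumes something about the $\db$-equation for functions. Without such an assumption it was not known whether a strip embedded in $\CP^N$ can be filled in; see \cite[Remark 3.4]{MD}, which refers to \cite[Problem 1]{DH}.

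We give a necessary and sufficient condition which is purely geometric. Following Ivashkovich \cite{Iv}, we call a Hermitian metric $\om$ \emph{plurinegative} if $\ddb\om$ is non-positive on every complex two-plane. K\"ahler metrics are plurinegative, and every compact complex surface has a plurinegative metric \cite{Ga}. A meromorphic map is \emph{generically injective} if it is holomorphic and injective on a dense open set.

\begin{theorem}\label{main}
For a strongly pseudoconcave end $X$ of dimension two the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ can be compactified.
\item[(ii)] Some strip admits an injective holomorphic immersion in some $\C^N$.
\item[(iii)] Some strip admits a generically injective meromorphic map to a complex manifold $Z$ which carries a complete plurinegative metric.
\end{enumerate}
If they hold and $b=a$, then $X$ has a completion which is a normal Stein space with finitely many singular points.
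\end{theorem}

The dimension of $Z$ is arbitrary, and nothing is assumed about its curvature or convexity. If $X$ is hyperconcave and $d<b$, then $-\ddb\log(d-\varphi)$ is a complete K\"ahler metric on $X_d$, so the choice $Z=X_d$ gives the theorem of \cite{MD}. Any other complete K\"ahler metric on $X_d$ would do equally well. The choice $Z=\CP^N$ answers the question above.

A single example (Example \ref{ex}) shows that no part of (iii) can be omitted. It is an end without completion which is K\"ahler, which immerses two-to-one in $\C^2$, and which has a strip embedded in a compact complex threefold.

Since non-K\"ahler metrics are allowed, strict plurisubharmonicity near $-\infty$ can be dropped from the theorem of \cite{MD}, in the following sense.

\begin{corollary}\label{weak}
Let $X$ be a complex surface and $\varphi:X\to(-\infty,a)$ a proper smooth plurisubharmonic function. If $\varphi$ is strictly plurisubharmonic on $X_e^d$ for some $e<d<a$, then the end $X_e^a$ can be compactified.
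\end{corollary}

For CR manifolds the theorem reads as follows.

\begin{corollary}\label{CR}
Let $M$ be a smooth compact strongly pseudoconvex CR manifold of dimension three. Assume that $M$ has a CR embedding in a manifold with a complete plurinegative metric, for instance in $\CP^N$, in a compact K\"ahler manifold, or in a compact complex surface. Then $M$ bounds a Stein space and has a CR embedding in some affine space.
\end{corollary}

Thus the CR function in the theorem of Sarkis is not needed when the ambient K\"ahler manifold is complete. Also, Kato \cite{Kat} classified the compact surfaces containing a non-separating real analytic strongly pseudoconvex hypersurface which bounds a Stein space. This last assumption now holds automatically.

The motivation of \cite{MD} came from quotients of the ball, and we return to them. Burns discovered that a quotient of $\B^n$, $n\geqslant3$, whose ideal boundary has a compact component, has only finitely many other ends, all of them cusps. Napier and Ramachandran \cite[Th.\ 4.1, 4.2]{NR} deduced this from a finite volume theorem in dimension at least three. The case $n=2$ is raised as a question in \cite{MY} and in \cite[\S9]{Kap}. Ramachandran settled it when the injectivity radius is bounded below \cite[Th.\ 9.6]{Kap}. Theorem \ref{main} supplies the step which was missing in general.

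\begin{corollary}\label{volume}
Let $(N,\om)$ be a connected complete K\"ahler surface with $\Ric\om\leqslant-\om$. Let $X\subset N$ be a non-empty open set with a proper smooth strictly plurisubharmonic function $\varphi:X\to(c,a)$, such that the sets $\{\varphi\geqslant d\}$, $c<d<a$, are closed in $N$. Then each $N\sm\{\varphi\geqslant d\}$ has finite volume.
\end{corollary}

\begin{corollary}\label{burns}
Let $\Gamma$ be a torsion-free discrete group of automorphisms of $\B^2$ with limit set $\Lambda$. If $(b\B^2\sm\Lambda)/\Gamma$ has a compact component, then it has no other component and $\Gamma$ is geometrically finite.
\end{corollary}

The proof of Theorem \ref{main} has four steps. In \S\ref{sL2} we prove an $L^2$ estimate for $(2,1)$-forms on surfaces with plurinegative metrics. In \S\ref{scont} we show that it applies to the maximal analytic continuation of a strip inside $Z$. In \S\ref{sfun} we pass from $(2,1)$-forms to $(0,1)$-forms by duality, which is possible because the dimension is two. In \S\ref{scomp} we construct the completion. Corollaries \ref{volume} and \ref{burns} are proved in \S\ref{sburns}.

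\section{An $L^2$ estimate on surfaces}\label{sL2}

Let $\om$ be a Hermitian metric on a complex surface and $dV=\om^2/2$. We normalize lengths so that $|dz_j|=1$ at a point where $\om=i\sum dz_j\wedge d\bar z_j$. If $\beta$ has type $(2,0)$ or $(0,2)$, $v$ has type $(0,1)$, and $\alpha$ has type $(1,1)$ with $\alpha\wedge\om=0$, then
\begin{equation}\label{alg}
|\beta|^2dV=\beta\wedge\bar\beta,\qquad
|v|^2dV=i\bar v\wedge v\wedge\om,\qquad
|\alpha|^2dV=-\alpha\wedge\bar\alpha .
\end{equation}
So the $L^2$ norm of $\beta$ does not depend on $\om$. When $\om$ increases, the $L^2$ norm of a $(0,1)$-form increases and, by duality, that of a $(2,1)$-form decreases.

\begin{defn}\label{almost}
A Hermitian surface $(S,\om)$ is \emph{almost complete} if for every compact $K\subset S$ and every $\eps>0$ there are an open set $U\supset K$, a plurinegative metric $\om'$ on $U$, and a smooth function $\theta:U\to[0,1]$ with compact support, such that
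\[
\om'\geqslant\om\ \text{ and }\ |d\theta|_{\om'}\leqslant\eps\ \text{ on }U,\qquad
\om'\leqslant2\om\ \text{ and }\ \theta=1\ \text{ on }K .
\]
\end{defn}

For complete K\"ahler surfaces the next result is the estimate of H\"ormander, Andreotti--Vesentini and Demailly \cite{De82}. Our proof replaces the K\"ahler identities by the signs in \eqref{alg}, a device familiar from compact surfaces (see e.g.\ \cite{Bu}).

\begin{theorem}\label{L2}
Let $S$ be a connected almost complete surface. Let $\psi$ be a smooth plurisubharmonic function on $S$ such that $\Theta=\ddb\psi$ is positive on a non-empty open set $W$. Let $f$ be a $\db$-closed $(2,1)$-form with $L^2_{\rm loc}$ coefficients which vanishes outside $W$ and satisfies
\[
A^2:=\int_W|f|^2_\Theta\,e^{-\psi}\,dV_\Theta<\infty .
\]
Then $f=\db u$ for a $(2,0)$-form $u$ with $\int_Se^{-\psi}u\wedge\bar u\leqslant A^2$.
\end{theorem}

We begin with some preparations. The surface $S$ is not compact, since $\psi$ is not constant. Adding $\Theta$ to $\om$ and to all the metrics $\om'$, we may assume that $\om\geqslant\Theta$. Put $D'=\partial+\partial\psi\wedge$ and $D=D'+\db$. Then
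\begin{equation}\label{conn}
\begin{gathered}
D^2=D'\db+\db D'=-\partial\db\psi\wedge{},\\
d(e^\psi\alpha\wedge\bar\beta)=e^\psi\big(D\alpha\wedge\bar\beta+(-1)^{\deg\alpha}\alpha\wedge\overline{D\beta}\,\big).
\end{gathered}
\end{equation}

Fix a smooth $(0,1)$-form $v_0$ with compact support. Fix also a connected open set $Q\Subset S$ with smooth boundary which contains $\supp v_0$ and meets $W$. Given a compact set $K\supset\overline Q$ and $\eps>0$, take $U,\om',\theta$ as in Definition \ref{almost}, and an open set $\Omega\Subset U$ with smooth boundary containing $\supp\theta$. In the rest of this section $\norm{\cdot}$ is the $L^2$ norm on $\Omega$ for the metric $\om'$ and the weight $e^{\psi}$.

\begin{lemma}\label{gauge}
There is $h\in C^\infty(\overline\Omega)$ with $h=0$ on $b\Omega$ such that $v=v_0-\db h$ satisfies $D'v\wedge\om'=0$ and $\norm v\leqslant C_0$. The constant $C_0$ does not depend on $K,\eps,U,\om',\Omega$.
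\end{lemma}

\begin{proof}
For any smooth function $h$, \eqref{conn} gives
\[
e^{-\psi}\,\ddb(|h|^2e^\psi)
=2\re(\bar h\,iD'\db h)+i\,\overline{\db h}\wedge\db h+iD'h\wedge\overline{D'h}+|h|^2\Theta .
\]
If $h=0$ on $b\Omega$, then $|h|^2e^\psi$ vanishes there to second order, so that
\[
\int_\Omega\ddb(|h|^2e^\psi)\wedge\om'=\int_\Omega|h|^2e^\psi\,\ddb\om'\leqslant0 .
\]
Therefore
\begin{equation}\label{energy}
E(h):=\norm{Dh}^2+\int_\Omega|h|^2e^\psi\,\Theta\wedge\om'
\leqslant2\,\Big|\int_\Omega\bar h\,e^\psi\,D'\db h\wedge\om'\Big| .
\end{equation}
The operator $h\mapsto iD'\db h\wedge\om'/dV_{\om'}$ is, up to terms of lower order, a constant multiple of the Laplace--Beltrami operator. Its Dirichlet problem thus has index zero. If $h$ lies in the kernel, then $Dh=0$ by \eqref{energy}. Hence $|h|^2e^\psi$ is locally constant, and $h=0$. So we can solve
\[
D'\db h\wedge\om'=D'v_0\wedge\om'\ \text{ on }\Omega,\qquad h=0\ \text{ on }b\Omega,
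\]
with $h$ smooth up to the boundary.

On $Q$ we have $\om\leqslant\om'\leqslant2\om$, so the right side of \eqref{energy} is at most $C\norm h_{L^2(Q,\om)}$. Next, $|d(|h|e^{\psi/2})|\leqslant|Dh|e^{\psi/2}$, and $\Theta$ is bounded below on a fixed ball in $Q\cap W$. The Poincar\'e inequality on $Q$ therefore gives $\norm h^2_{L^2(Q,\om)}\leqslant CE(h)$. These constants depend only on $v_0,Q,\om,\psi$. It follows that $E(h)$ is bounded by such a constant, and so is $\norm v\leqslant\norm{v_0}+E(h)^{1/2}$.
\end{proof}

\begin{lemma}\label{basic}
The form $v$ of Lemma \ref{gauge} satisfies
\[
I:=\int_\Omega\theta^2e^\psi\,i\bar v\wedge v\wedge\Theta\leqslant\big(\norm{\db v_0}+\eps C_0\big)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{conn}, \eqref{alg} and the equation $D'v\wedge\om'=0$,
\[
d(e^\psi Dv\wedge\bar v)=e^\psi\big(|\db v|^2dV_{\om'}-|D'v|^2dV_{\om'}-i\bar v\wedge v\wedge\Theta\big).
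\]
Multiply by $\theta^2$ and apply Stokes' formula. This gives
\[
I+\norm{\theta D'v}^2\leqslant\norm{\db v}^2+2\eps\norm v\big(\norm{\theta D'v}+\norm{\db v}\big).
\]
Now use $2\eps\norm v\,\norm{\theta D'v}\leqslant\norm{\theta D'v}^2+\eps^2\norm v^2$ and $\db v=\db v_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
The function $h$ is a limit of test functions in the Sobolev space $H^1(\Omega)$, and $\db f=0$. Hence $\int_\Omega f\wedge\db h=0$, and
\[
\int_Sf\wedge v_0=\int_\Omega\theta f\wedge v+\int_\Omega(1-\theta)f\wedge v .
\]
Apply the Cauchy--Schwarz inequality for the metric $\Theta$ to both terms. By Lemma \ref{basic} and the inequality $\Theta\leqslant\om'$,
\[
\Big|\int_Sf\wedge v_0\Big|\leqslant A\big(\norm{\db v_0}+\eps C_0\big)
+C_0\Big(\int_{W\sm K}|f|_\Theta^2e^{-\psi}dV_\Theta\Big)^{1/2}.
\]
The number $\norm{\db v_0}$ does not depend on the metric. Letting $\eps\to0$ and letting $K$ exhaust $S$, we get $|\int_S f\wedge v_0|\leqslant A\norm{\db v_0}$ for every test form $v_0$. By the Hahn--Banach theorem there is a $(2,0)$-form $u$, with the stated bound, such that $\int_S f\wedge v_0=-\int_S u\wedge\db v_0$ for all $v_0$. This means that $\db u=f$.
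\end{proof}

\section{Analytic continuation of a strip}\label{scont}

In this section and the next we assume condition (iii) of Theorem \ref{main}. Let $F:X_e^d\dashrightarrow Z$ be the map. Its points of indeterminacy form a discrete set. After shrinking $(e,d)$, we may thus assume that $F$ is holomorphic and, by Sard's theorem, that $\varphi$ has no critical point in the strip.

The set where $F$ is not an immersion is analytic of dimension at most one. Every irreducible curve contained in a fibre of $F$ is one of its components, and only finitely many components meet a given compact set. After shrinking once more, the set $B$ of points of $Z$ with non-discrete fibre is therefore finite.

Let $Y$ be one of the finitely many components of the strip, and write $Y_t=Y\cap X_t$ and $Y_s^t=Y\cap X_s^t$. The sets $Y_t$ are connected, since $Y$ is the product of a level set and an interval. All $L^2$ norms on $Y$ refer to the metric $\ddb\varphi$. The aim of this section is the following statement.

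\begin{proposition}\label{H}
Let $e<s<t<d$. There is a constant $C$ such that every $\db$-closed $(2,1)$-form $f\in L^2(Y_t)$ which vanishes on $Y_s$ can be written $f=\db u$ on $Y_t$, with $\norm u_{Y_t}\leqslant C\norm f_{Y_t}$.
\end{proposition}

The manifold $Z'=Z\sm B$ also has a complete plurinegative metric. Indeed, let $\xi$ be a smooth function on $Z'$ which equals $-\log(-\log|z|^2)$ in coordinates centred at each point of $B$ and vanishes outside a compact subset of $Z$. Near $B$ we have $\ddb\xi\geqslant i\partial\xi\wedge\db\xi$, so it suffices to add a small multiple of $\ddb\xi$ to the given metric. We denote the new metric by $\om$.

Let $\mathcal G$ be the set of germs of two-dimensional complex submanifolds of $Z'$, and let $\iota:\mathcal G\to Z'$ send a germ to its base point. The germs of a locally closed submanifold at its various points form, by definition, a basic open set and a chart. By the identity theorem $\mathcal G$ is Hausdorff. It is a complex surface and $\iota$ is an immersion. Its components carry the metric $\iota^*\om$, so they are metrizable and hence second countable.

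Let $Y^\circ$ be the set of points of $Y\sm F^{-1}(B)$ at which $F$ is an immersion. It is the complement of a proper analytic subset of $Y$. Taking the germ of the image of $F$ defines a local biholomorphism $\widetilde F:Y^\circ\to\mathcal G$.

\begin{lemma}\label{closed}
The map $\widetilde F$ is injective, and $\widetilde F(L\cap Y^\circ)$ is closed in $\mathcal G$ for every compact set $L\subset Y$.
\end{lemma}

\begin{proof}
If $\widetilde F$ identified two points, it would identify two disjoint open sets. This is impossible, as $F$ is injective on a dense open set.

Let $y_k\in L\cap Y^\circ$, $y_k\to y\in L$, and $\widetilde F(y_k)\to x\in\mathcal G$. Then $F(y)=\iota(x)\notin B$. Represent $x$ by a closed submanifold $T$ of a neighbourhood of $F(y)$. For large $k$, $F$ maps a neighbourhood of $y_k$ into $T$. By the identity theorem it maps a neighbourhood of $y$ into $T$. Since $y$ is isolated in its fibre, $F$ is a branched covering from a neighbourhood of $y$ onto an open subset of $T$. Its degree is one, by generic injectivity. Hence $y\in Y^\circ$ and $x=\widetilde F(y)$.
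\end{proof}

We identify $Y^\circ$ with its image and denote by $\Sigma$ the component of $\mathcal G$ which contains it. This is the maximal analytic continuation of $Y^\circ$ in $Z'$. The metric $\iota^*\om$ need not be complete on $\Sigma$. We correct this with the help of a radius of convergence, in the spirit of Hartogs and Cartan--Thullen.

\begin{lemma}\label{radius}
Let $O\Subset Z'$ be open and $\Sigma_O=\Sigma\cap\iota^{-1}(O)$. There are a plurinegative metric $\om_1$ and a smooth function $\mu_1\geqslant0$ on $\Sigma_O$ such that
\begin{enumerate}
\item[(a)] $\om_1+\ddb\mu_1\geqslant0$;
\item[(b)] every path $[0,1)\to\Sigma_O$ of finite $\iota^*\om$-length on which $\mu_1$ is bounded has a limit in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p:G\to Z'$ be the Grassmann bundle of complex two-planes in $TZ'$, and let $\gamma:\Sigma\to G$ be the holomorphic map which sends a germ to its tangent plane. The curvature of the dual determinant of the tautological bundle is a closed real $(1,1)$-form $\eta$ on $G$, positive on the fibres. For $k$ large, $\widehat\om=k\,p^*\om+\eta$ is positive on $p^{-1}(\overline O)$. Then $\gamma^*\widehat\om$ is a plurinegative metric on $\Sigma_O$, and $\om_1$ will be a multiple of it.

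Local coordinates $(z,w)\in\C^2\times\C^{\dim Z-2}$ on $Z'$ give coordinates $(z,w,P)$ on $G$, where the matrix $P$ stands for the plane $dw=P\,dz$. Choose finitely many such charts $\Omega_\alpha$, on which $|z|<1$, and open sets $\Omega''_\alpha\Subset\Omega'_\alpha\Subset\Omega_\alpha$ such that the $\Omega''_\alpha$ cover $p^{-1}(\overline O)$. On $\gamma^{-1}(\Omega_\alpha)$ the functions $z$ are local coordinates, and we put
\[
a_\nu=\frac{\partial_z^\nu P}{\nu!},\qquad
\rho_\alpha=\max\Big(1,\ \sup_{|\nu|\geqslant1}|a_\nu|^{1/|\nu|}\Big).
\]
Here $|a_\nu|$ is the largest modulus of an entry. (If $\dim Z=2$, then $\rho_\alpha=1$.) By Cauchy's inequalities $\rho_\alpha$ is finite.

\emph{The function $\log\rho_\alpha$ is continuous and plurisubharmonic.} Let $\rho=\rho_\alpha(x)$, and let $x'$ be a nearby point with $|z_j(x')-z_j(x)|\leqslant\delta/\rho$, where $\delta<1$. Re-expanding the Taylor series gives
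\[
|a_\nu(x')|\leqslant\rho^{|\nu|}(1-\delta)^{-|\nu|-2}\qquad(|\nu|\geqslant1).
\]
Hence $\rho_\alpha(x')\leqslant(1-\delta)^{-3}\rho$, and $\rho_\alpha$ is upper semicontinuous. On the other hand $\log\rho_\alpha$ is the supremum of the continuous plurisubharmonic functions $|\nu|^{-1}\log^+|a_\nu|$. The assertion follows.

\emph{Bidiscs in $\Sigma$.} Suppose that $\gamma(x)\in\overline{\Omega'_\alpha}$. The Taylor series of $P$ at $x$, and therefore that of $w$, converges on the bidisc of radius $1/\rho_\alpha(x)$ about $z(x)$. For small $\delta$ we have, on the bidisc of radius $\delta/\rho_\alpha(x)$,
\[
|P-P(x)|\leqslant(1-\delta)^{-2}-1,\qquad|w-w(x)|\leqslant C\delta .
\]
So if $\delta$ is small, independently of $x$, the graph of $w$ over this bidisc is a submanifold of $Z'$. All its germs belong to $\Sigma$, because $\Sigma$ is a component of $\mathcal G$. We have proved:
\begin{enumerate}
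\item[$(*)$] For all small $\delta>0$, every $x\in\gamma^{-1}(\overline{\Omega'_\alpha})$ has a neighbourhood in $\Sigma$ which $z$ maps biholomorphically onto the bidisc of radius $\delta/\rho_\alpha(x)$ about $z(x)$. On it, $\gamma$ stays within coordinate distance $C\delta$ of $\gamma(x)$.
\end{enumerate}

\emph{Comparison of charts.} We claim that $\rho_\beta\leqslant C\rho_\alpha$ on $\gamma^{-1}(\overline{\Omega'_\alpha}\cap\overline{\Omega'_\beta})$. Let $x$ be in this set. If $\delta$ is small, $\gamma$ maps the neighbourhood in $(*)$ into a fixed compact subset of $\Omega_\alpha\cap\Omega_\beta$. The Jacobian matrix of $z_\beta$ with respect to $z_\alpha$ along $\Sigma$ is $J\circ\gamma$, where
\[
J=\frac{\partial z_\beta}{\partial z_\alpha}+\frac{\partial z_\beta}{\partial w_\alpha}P_\alpha
\]
is an invertible holomorphic matrix on $\Omega_\alpha\cap\Omega_\beta$. Fix $\delta$, independent of $x$, so small that $J(\gamma(x))^{-1}J\circ\gamma$ is within $1/2$ of the identity on this neighbourhood. Then $z_\beta$ is injective there, and its image contains a bidisc of radius $\delta'/\rho_\alpha(x)$ about $z_\beta(x)$, with $\delta'>0$ independent of $x$. On that bidisc $P_\beta$ is bounded by a constant. Cauchy's inequalities give the claim.

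\emph{Patching.} Apply Richberg's approximation theorem \cite{Ri} to the continuous strictly plurisubharmonic function $\log\rho_\alpha+|z|^2$. We obtain a smooth plurisubharmonic function $\ell_\alpha$ on $\gamma^{-1}(\Omega_\alpha)$ with $0\leqslant\ell_\alpha-\log\rho_\alpha\leqslant2$. By the claim, $|\ell_\alpha-\ell_\beta|\leqslant C_1$ on $\gamma^{-1}(\overline{\Omega'_\alpha}\cap\overline{\Omega'_\beta})$. Take smooth functions $\chi_\alpha:G\to[0,1]$, supported in $\Omega'_\alpha$ and equal to $1$ on $\Omega''_\alpha$. For $x\in\Sigma_O$ let $\mu_1(x)$ be the regularized maximum \cite[Ch.\ I, \S5.E]{De} of the numbers
\[
\ell_\alpha(x)+(C_1+3)\chi_\alpha(\gamma(x)),\qquad\text{for those $\alpha$ with }\gamma(x)\in\Omega'_\alpha .
\]
We regularize so that an entry which is smaller than another by $2$ has no influence. This is the case for the entry $\alpha$ when $\gamma(x)$ is near $b\Omega'_\alpha$, so $\mu_1$ is smooth. Each entry has complex Hessian at least $-C_2\gamma^*\widehat\om$, and hence so has $\mu_1$. This is (a), with $\om_1=C_2\gamma^*\widehat\om$.

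Finally, if $\mu_1(x)\leqslant m$, then $\rho_\alpha(x)\leqslant e^m$ whenever $\gamma(x)\in\Omega'_\alpha$. By $(*)$, a closed $\iota^*\om$-ball in $\Sigma$ about $x$, of a radius depending only on $m$, is compact. This implies (b).
\end{proof}

The level sets of $\varphi$ may fail to separate $\Sigma$, so we pass to a covering. Let $s,t$ be as in Proposition \ref{H} and choose $e<s_0<s_1<s<t<t_0<d$. Let $\kappa:(e,d)\to[0,1]$ be smooth, equal to $0$ on $(e,s_0]$, equal to $1$ on $[t_0,d)$, and strictly increasing on $[s_0,t_0]$. Define $\tau=\exp(2\pi i\,\kappa\circ\varphi)$ on $Y^\circ$ and $\tau=1$ on $\Sigma\sm Y^\circ$. By Lemma \ref{closed}, $\tau$ is smooth. Thus
\[
\widetilde\Sigma=\{(x,r)\in\Sigma\times\R:\ \tau(x)=e^{2\pi ir}\}
\]
is an unramified covering of $\Sigma$. We embed $Y^\circ$ in it by $y\mapsto(y,\kappa(\varphi(y)))$. Then $\{0<r<1\}=Y^\circ\cap Y_{s_0}^{t_0}$.

Let $S$ be the component of $\{r<\kappa(t)\}$ which contains $Y^\circ\cap Y_t$. The set $Y^\circ\cap\{s_1\leqslant\varphi<t\}$ equals $S\cap\{r\geqslant\kappa(s_1)\}$, so it is closed in $S$. Hence functions and forms on $Y^\circ\cap Y_t$ which vanish for $\varphi<s_1$ extend by zero to $S$. We keep the notation $\iota,\om,\om_1,\mu_1$ for the pull-backs to $S$.

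\begin{lemma}\label{Salmost}
The surface $(S,\om)$ is almost complete.
\end{lemma}

\begin{proof}
Let $K\subset S$ be compact and $L>0$. Let $O$ be the $(L+2)$-neighbourhood of $\iota(K)$ in $Z'$. It is relatively compact, because $Z'$ is complete. Put $U=S\cap\iota^{-1}(O)$ and take $\om_1,\mu_1$ from Lemma \ref{radius}.

Let $\mu_2$ be a smooth convex non-decreasing function of $\varphi$ which vanishes for $\varphi\leqslant s_1$ and tends to $+\infty$ as $\varphi\to t$. Extended by zero, it is plurisubharmonic on $S$. Put $\mu=2+\mu_1+\mu_2$ and
\[
\om'=\om+\delta\big(\om_1+\ddb(\mu-\log\mu)\big)\quad\text{on }U .
\]
Since $\ddb(\mu-\log\mu)=(1-\mu^{-1})\,\ddb\mu+\mu^{-2}\,i\partial\mu\wedge\db\mu$, property (a) gives
\[
\om'\geqslant\om+\delta\,i\partial\log\mu\wedge\db\log\mu .
\]
The metric $\om'$ is plurinegative, and $\om'\leqslant2\om$ on $K$ if $\delta>0$ is small.

Consider a path $[0,1)\to U$ which starts in $K$ and has $\om'$-length at most $L+1$. Then $\mu$ is bounded on it. By (b) its projection has a limit in $\Sigma$, so the path has a limit in $\widetilde\Sigma$. The limit lies in $S$ because $\mu_2$ is bounded, and it lies over $O$ by the choice of $O$. So the path converges in $U$.

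In particular, unit speed geodesics of $\om'$ issuing from $K$ exist up to time $L+1$. By the Hopf--Rinow argument the closed $L$-neighbourhood of $K$ in $(U,\om')$ is compact. Smoothing a function of the distance to $K$, we get a cut-off function $\theta$ with $|d\theta|_{\om'}\leqslant C/L$, where $C$ is an absolute constant. Since $L$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{H}]
Let $\lambda$ be a smooth convex function on $\R$ with $\lambda=0$ on $(-\infty,s_1]$ and $\lambda'>0$ on $(s_1,\infty)$. Extended by zero, $\psi=\lambda\circ\varphi$ is bounded and plurisubharmonic on $S$. On $W=Y^\circ\cap Y_s^t$ the metrics $\ddb\psi$ and $\ddb\varphi$ are equivalent. Extend $f$ by zero to $S$ and apply Theorem \ref{L2}. We get a solution $u$ on $Y^\circ\cap Y_t$ with the required bound. An equation $\db u=f$ between locally square integrable forms extends across a proper analytic subset \cite[Lemme 6.9]{De82}. Hence it holds on $Y_t$.
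\end{proof}

\section{Existence of holomorphic functions}\label{sfun}

From now on $Z$ enters only through Proposition \ref{H}. We recall two classical facts about a strongly pseudoconcave end.

First, let $q$ be the Levi polynomial of $\varphi$ at a point $x_0\in X_b$, in coordinates $z$ centred at $x_0$. It is holomorphic, $q(x_0)=0$, and near $x_0$
\begin{equation}\label{levi}
\varphi\geqslant\varphi(x_0)+\re q+c_0|z|^2,\qquad c_0>0 .
\end{equation}
So a non-constant holomorphic disc in $\{q=0\}$ passes through $x_0$, and $\varphi>\varphi(x_0)$ on it away from the centre.

Second, the Hartogs theorem of Andreotti--Grauert \cite[Th.\ 15]{AG} holds: a holomorphic section over $X_e^d$ of a holomorphic line bundle on $X_d$ extends uniquely to $X_d$. This applies in particular to the end $Y$.

The next lemma is a quantitative form of concavity.

\begin{lemma}\label{concave}
Let $e<s<s'<t'<t<d$. There is a constant $C$ such that
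\[
\norm\sigma_{Y_{s'}^t}\leqslant C\big(\norm{\db\sigma}_{Y_s^t}+\norm\sigma_{Y_{t'}^t}\big)
\]
for every function or $(2,0)$-form $\sigma\in L^2_{\rm loc}(Y_s^t)$ for which the right side is finite.
\end{lemma}

\begin{proof}
Let $r\in[s',t']$ and $\varphi(x_0)=r$. As $x_0$ is not critical, we can choose coordinates with $z_2=q$. By \eqref{levi} there is a bidisc $\Delta_1\times\Delta_2\Subset Y_s^t$ centred at $x_0$ such that $\varphi>r$ on the closure of $R=(\Delta_1\sm\frac12\Delta_1)\times\Delta_2$. Let $\chi(z_1)$ be a cut-off function in $\Delta_1$, equal to $1$ on $\frac12\Delta_1$. Then $\chi\sigma$ is the Cauchy transform in $z_1$ of $\partial(\chi\sigma)/\partial\bar z_1$. This transform is bounded on $L^2(\Delta_1)$, so
\[
\norm\sigma_{\frac12\Delta_1\times\Delta_2}\leqslant C\big(\norm{\db\sigma}_{Y_s^t}+\norm\sigma_R\big).
\]
Put $n(r)=\norm\sigma_{Y_r^t}$. Covering $Y\cap\{\varphi=r\}$ by finitely many sets $\frac12\Delta_1\times\Delta_2$, we find $\delta_r>0$ such that
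\[
n(r-\delta_r)\leqslant C_r\big(\norm{\db\sigma}_{Y_s^t}+n(r+\delta_r)\big).
\]
Finitely many intervals $(r-\delta_r,r+\delta_r)$ cover $[s',t']$, and the lemma follows by iteration.
\end{proof}

Together with Proposition \ref{H}, this gives a closed range estimate for $(2,0)$-forms.

\begin{lemma}\label{range}
Let $e<s<s'<t<d$. There is a constant $C$ with the following property. If $\sigma\in L^2_{\rm loc}(Y_s^t)$ is a $(2,0)$-form with $\sigma\in L^2(Y_{s'}^t)$ and $\db\sigma\in L^2(Y_s^t)$, then there is a holomorphic $2$-form $\sigma_0$ on $Y_t$ such that
\[
\norm{\sigma-\sigma_0}_{Y_{s'}^t}\leqslant C\norm{\db\sigma}_{Y_s^t}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the space of holomorphic $2$-forms in $L^2(Y_{s'}^t)$. They all extend to $Y_t$. If the lemma fails, there are thus forms $\sigma_j$ on $Y_s^t$ with
\[
\norm{\sigma_j}_{Y_{s'}^t}=1,\qquad\sigma_j\perp\mathcal A\ \text{ in }L^2(Y_{s'}^t),\qquad\norm{\db\sigma_j}_{Y_s^t}\to0 .
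\]
By Lemma \ref{concave} the sequence is bounded in $L^2_{\rm loc}(Y_s^t)$. By ellipticity and Rellich's lemma, a subsequence converges in $L^2_{\rm loc}(Y_s^t)$ to a holomorphic form. On $Y_{s'}^t$ the limit belongs to $\mathcal A$ and is orthogonal to $\mathcal A$. So it vanishes there, and hence on $Y_s^t$.

Fix $s_1\in(s,s')$ and a smooth function $\chi$ of $\varphi$, equal to $0$ on $Y_{s_1}$ and to $1$ on $Y_{s'}^t$. Along the subsequence, $\db(\chi\sigma_j)\to0$ in $L^2(Y_t)$. By Proposition \ref{H} we can write $\db(\chi\sigma_j)=\db u_j$ with $u_j\to0$ in $L^2(Y_t)$. The restriction of $\sigma_j-u_j$ to $Y_{s'}^t$ lies in $\mathcal A$. Hence $1=(\sigma_j,\sigma_j)=(\sigma_j,u_j)\to0$, a contradiction.
\end{proof}

On a surface, $(2,1)$-forms are the test forms for $(0,1)$-forms. We use this to solve the $\db$-equation for functions.

\begin{proposition}\label{solve}
Let $e<s'<t'<t<d$. Let $f$ be a smooth $\db$-closed $(0,1)$-form on $Y_t$ which vanishes on $Y_{s_0}$ for some $s_0>e$. Then $f=\db\Phi$ on $Y_{s'}^{t'}$ for a smooth function $\Phi$.
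\end{proposition}

\begin{proof}
By the Hahn--Banach theorem and elliptic regularity, it suffices to prove that
\begin{equation}\label{dual}
\Big|\int f\wedge g\Big|\leqslant C\norm{\db g}
\end{equation}
for all smooth $(2,1)$-forms $g$ with compact support in $Y_{s'}^{t'}$.

Fix $s\in(e,s')$. Extend a test function $h$ on $Y_t$ by zero, and apply Lemma \ref{concave} with an outer layer lying in $\{\varphi>t\}$. This gives $\norm h_{Y_{s'}^t}\leqslant C\norm{\db h}_{Y_s^t}$. So the linear form
\[
\db h|_{Y_s^t}\longmapsto\int h\,\db g
\]
is well defined and has norm at most $C\norm{\db g}$. Write it as $\int g'\wedge\db h$, where $g'$ is a $(2,1)$-form in $L^2(Y_s^t)$, and extend $g'$ by zero to $Y_t$. Then
\[
\db g'=\db g\ \text{ on }Y_t,\qquad\norm{g'}\leqslant C\norm{\db g}.
\]

By Proposition \ref{H}, $g-g'=\db\sigma$ with $\sigma\in L^2(Y_t)$. On $Y_{t'}^t$ we have $\db\sigma=-g'$. Fix $t''\in(t',t)$. By Lemma \ref{range}, after subtracting from $\sigma$ a holomorphic form on $Y_t$, we may assume that
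\[
\norm\sigma_{Y_{t''}^t}\leqslant C\norm{g'} .
\]
Let $\theta$ be a smooth function of $\varphi$, equal to $1$ for $\varphi\leqslant t''$ and to $0$ for $\varphi$ near $t$. Then $\theta f$ has compact support in $Y_t$, and
\[
\int f\wedge g=\int\theta f\wedge(g'+\db\sigma)=\int\theta f\wedge g'+\int\db\theta\wedge f\wedge\sigma .
\]
Both terms on the right are bounded by $C\norm{g'}$. This proves \eqref{dual}.
\end{proof}

We can now build peak functions, much as in \cite[\S\S2--3]{MD}. Below, $|\cdot|$ is the maximum norm on $\C^N$.

\begin{corollary}\label{peak}
For every $t\in(e,d)$ there are $e<s'<s''<s^*<t$ and an injective holomorphic immersion $\alpha:Y_{s'}^t\to\C^N$ such that $|\alpha|<1/2$ on $Y\cap\{\varphi=s''\}$ and $|\alpha|>1$ on $Y_{s^*}^t$.
\end{corollary}

\begin{proof}
Fix $s\in(e,t)$ and put $M=Y\cap\{\varphi=t\}$. Let $x_0\in M$, take $z$ and $q$ as in \eqref{levi}, and put $z_0=1$. Let $\chi$ be a cut-off function with small support, equal to $1$ near $x_0$. For small $\delta>0$ the forms $z_jq^{-2}\db\chi$, $j=0,1,2$, are smooth and $\db$-closed on $Y_{t+2\delta}$. By Proposition \ref{solve} they equal $\db\Phi_j$ on $Y_s^{t+\delta}$. The functions
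\[
g_j=\chi z_jq^{-2}-\Phi_j
\]
are holomorphic on $Y_s^t$ and smooth up to $M\sm\{x_0\}$, and $|g_0|\to\infty$ at $x_0$. The $\Phi_j$ are holomorphic near $x_0$, so the quotients
\[
\frac{g_j}{g_0}=\frac{z_j-q^2\Phi_j}{1-q^2\Phi_0}=z_j+O(|z|^2),\qquad j=1,2,
\]
extend to holomorphic coordinates at $x_0$.

Thus $(g_0,g_1,g_2)$ is an injective immersion on the part of $Y_t$ near $x_0$. Moreover $g_0$ separates the points of $Y_t$ near $x_0$ from those near any other given point of $M$. By compactness of $M\times M$, finitely many of these functions define an injective immersion of some $Y_{s'}^t$.

Fix $s''\in(s',t)$ and rescale them to have modulus less than $1/2$ on $\{\varphi=s''\}$. Rescale in the same way the function $g_0$ attached to each $x_0\in M$. It still has modulus greater than $1$ near $x_0$. Adding finitely many of these functions we obtain $\alpha$.
\end{proof}

\section{The compactification}\label{scomp}

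Our hypothesis concerns a single strip, so we must show that a completion of one strip contains the whole end. That embeddability passes from one level set to the others is a theorem of Epstein and Henkin \cite{EH}. We include a short proof of the form we need.

\begin{lemma}\label{inward}
Let $X$ be a strongly pseudoconcave end of dimension two. Let $V$ be a completion of a strip $X_e^d$ which is a normal Stein space of pure dimension two. Then the inclusion $X_e^d\subset V$ extends to a biholomorphism of $X_d$ onto an open subset of $V$.
\end{lemma}

\begin{proof}
The space $V$ has finitely many singular points, so it embeds as an analytic subset of some $\C^N$. By the Hartogs theorem the inclusion extends to a holomorphic map $\Psi:X_d\to\C^N$. Every component of $X_d$ meets the strip, since $\varphi$ has no local maximum. Hence $\Psi(X_d)\subset V$.

Let $u$ be the function on $V$ equal to $\varphi$ on $X_e^d$ and to $e$ elsewhere. It is continuous and plurisubharmonic. For $\eps>0$ and $c<s<e$, consider the strictly plurisubharmonic function $u\circ\Psi+\eps(\varphi-e)$ on the compact set $\{s\leqslant\varphi\leqslant e\}$. By \eqref{levi}, each point of this set with $\varphi<e$ is the centre of a holomorphic disc contained in the set. So the maximum is attained on $\{\varphi=e\}$. Letting $\eps\to0$ we get $u\circ\Psi\leqslant e$ on $\{\varphi\leqslant e\}$, that is,
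\begin{equation}\label{avoid}
\Psi(\{\varphi\leqslant e\})\cap X_e^d=\varnothing .
\end{equation}

By \eqref{avoid}, a positive-dimensional component of a fibre of $\Psi$ would be a closed subset of $\{\varphi\leqslant e\}$. Then $\varphi$ would attain a maximum on it, which is impossible. So the fibres are discrete. Since $V$ is normal of dimension two, $\Psi$ is open.

Let $E$ be the closure in $X_d\times X_d$ of the set of pairs $(x,y)$ with $x\neq y$ and $\Psi(x)=\Psi(y)$, and suppose that $E\neq\varnothing$. It is an analytic set, being a union of irreducible components of $\{\Psi(x)=\Psi(y)\}$. Both projections of $E$ have discrete fibres. As $\Psi$ is open, $E$ has dimension two at every point. By \eqref{avoid}, $E\subset\{\varphi\leqslant e\}^2$, so $\min(\varphi(x),\varphi(y))$ attains its maximum on $E$ at some point $(x_0,y_0)$.

Let $q$ be the Levi polynomial at $x_0$. The set $E\cap\{q(x)=0\}$ contains a non-constant holomorphic disc $(x(\zeta),y(\zeta))$ centred at $(x_0,y_0)$. Both its components are non-constant. By \eqref{levi}, $\varphi(x(\zeta))>\varphi(x_0)$ for all small $\zeta\ne0$. By the maximum principle, $\varphi(y(\zeta))>\varphi(y_0)$ for some arbitrarily small $\zeta$. This contradicts the choice of $(x_0,y_0)$.

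So $\Psi$ is injective. An injective open holomorphic map into a normal space is biholomorphic onto its image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(ii). Let $X_e^d$ be a strip. Extend $\max(\varphi,e)$ by the value $e$ to $(\widehat X\sm X)\cup X_d$. This function shows that the latter space is strongly pseudoconvex, and that no compact analytic set without isolated points meets $X_e^d$. Its Remmert reduction \cite{Gr} is thus a Stein space containing $X_e^d$, and (ii) holds for any relatively compact substrip.

(ii)$\Rightarrow$(iii). Take $Z=\C^N$.

(iii)$\Rightarrow$(i). Take $Y$ as in \S\ref{scont} and $\alpha$ as in Corollary \ref{peak}. We fill in $Y_{s^*}^t$ by the construction of \cite[Prop.\ 3.2]{AS} and \cite[\S3]{MD}. Let $P_r=\{|z|<r\}\subset\C^N$. The map $\alpha$ identifies
\[
H=Y_{s''}^t\cap\{1/2<|\alpha|<1\}
\]
with a closed two-dimensional submanifold of $P_1\sm\overline P_{1/2}$. By the Hartogs theorem for analytic sets \cite[Th.\ VII.D.6]{GR}, there are $r\in[1/2,1)$ and an analytic subset $A$ of $P_1$, of pure dimension two, which agrees with $\alpha(H)$ outside $\overline P_r$. Gluing $A$ to $Y_{s''}^t\cap\{|\alpha|>r\}$ by means of $\alpha$ gives a completion of $Y_{s^*}^t$. Normalize it and take the Remmert reduction. As above, this does not change $Y_{s^*}^t$.

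Do this for each component $Y$, with the same $t$. The disjoint union $V$ of the resulting spaces is a normal Stein completion of $X_{s^*}^t$, for $s^*$ close to $t$. By Lemma \ref{inward}, $X_t$ is an open subset of $V$. Gluing $V$ and $X$ along $X_t$ gives a normal completion $\widehat X$ with finitely many singular points.

If $b=a$, then $\widehat X$ is strongly pseudoconvex. An irreducible compact analytic set of positive dimension in $\widehat X$ cannot meet $\{\varphi>s^*\}$, so it would lie in the Stein space $V$. There is therefore no such set, and $\widehat X$ is Stein.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
The function $\chi=-\log(d-\varphi)$ is proper from $X_d$ to $\R$, and $\ddb\chi\geqslant i\partial\chi\wedge\db\chi$. So $g+\ddb\chi$ is complete for every Hermitian metric $g$ on $X_d$. Compact components of $X_d$ do not meet $X_e^d$. By Theorem \ref{main}, it remains to check that every connected non-compact surface has a metric $g$ with $\ddb g=0$. This is the non-compact version of Gauduchon's theorem, and we recall the argument.

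Fix a Hermitian metric $g_0$ and an exhaustion by connected open sets $\Omega_j$ with compact closure and smooth boundary. The operator $Lh=\ddb h\wedge g_0$ satisfies the maximum principle. So the Dirichlet problem on $\Omega_j$ is uniquely solvable for $L$ and for its adjoint $u\mapsto\ddb(ug_0)$. Let $u_j$ solve $\ddb(u_jg_0)=0$ with $u_j=1$ on $b\Omega_j$.

If $k\geqslant0$ is a test form of top degree and $Lh=-k$ with $h=0$ on $b\Omega_j$, then $h\geqslant0$. Green's formula expresses $\int u_jk$ as the integral of the inner normal derivative of $h$ against a positive density. Hence $u_j\geqslant0$. By Harnack's inequality and elliptic estimates, a subsequence of $u_j/u_j(x_0)$, with $x_0\in\Omega_1$ fixed, converges to a positive solution $u$. Take $g=ug_0$.
\end{proof}

In Corollary \ref{weak} the surface $X$ itself need not have a completion. For instance, blow up the punctured ball at a sequence of points tending to the origin and take $\varphi=\log|z|^2+|z|^2$. A completion would contain a strongly pseudoconvex surface with infinitely many compact irreducible curves, which does not exist.

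\begin{proof}[Proof of Corollary \ref{CR}]
Let $M\subset Z$. Locally $M$ is the graph of a CR map over a strongly pseudoconvex hypersurface of $\C^2$. By Lewy's theorem this map extends holomorphically to the pseudoconvex side, smoothly up to the boundary. By uniqueness, the graphs of the extensions fit together near $M$ to a complex surface in $Z$ with boundary $M$.

Let $\varphi$ be a strictly plurisubharmonic defining function of $M$ on this surface. For small $\eps$, the set $\{-\eps<\varphi<0\}$ is a strongly pseudoconcave end satisfying (iii). So $M$ is the smooth boundary of a Stein space with finitely many singular points. By the theorem of Heunemann \cite{He} and Ohsawa \cite{Oh}, such a space is a relatively compact domain in a larger Stein space. Hence $M$ embeds in an affine space, as in the proof of \cite[Th.\ 1.1]{MY}.
\end{proof}

Compact K\"ahler manifolds and compact surfaces are admissible targets in Theorem \ref{main}. One might hope that every compact complex manifold is. The following example shows that this fails already in dimension three. The end in it is of a known type (compare \cite{Ba,Fa}), and the threefold is built in the manner of the Inoue surfaces.

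\begin{example}\label{ex}
Consider the real manifold $T=\C\times\C^*$ with coordinates $(x,w)$. Give it the complex structure for which
\[
z_1=\re x+i\re w^2,\qquad z_2=\im x+i\im w^2
\]
are holomorphic. Then $T$ is the connected double cover of $\C^2\sm\R^2$. Let $X$ be its quotient by the translations of $x$ by $\Z[i]$. With
\[
\varphi=|w|^4=(\im z_1)^2+(\im z_2)^2:X\to(0,\infty),
\]
it is a strongly pseudoconcave end.

Let $f$ be holomorphic on a strip and $k\in\Z^2$. The average of $fe^{-2\pi ik\cdot z}$ under the translations of $x$ is holomorphic and independent of $x$. It is therefore constant, as the strip is connected. Hence $f$ has a Fourier series $\sum c_ke^{2\pi ik\cdot z}$ with constant coefficients, and $f(x,-w)=f(x,w)$. So condition (ii) fails, and $X$ has no completion.

The end $X$ is K\"ahler, and $(e^{2\pi iz_1},e^{2\pi iz_2})$ is a two-to-one immersion of $X$ in $\C^2$. Thus neither completeness nor generic injectivity can be omitted from (iii).

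Now denote by $\alpha\mapsto\alpha'$ the conjugation of $\Z[\sqrt2]$. Put $\lambda=3+2\sqrt2$, so that $\lambda'=\lambda^{-1}$. The lattice
\[
L=\{(\alpha+i\beta,\ \alpha'+i\beta'):\ \alpha,\beta\in\Z[\sqrt2]\}\subset\C\times\C
\]
acts holomorphically on $T\times\C$, with coordinates $(x,w,\zeta)$, by translations of $(x,\zeta)$. It is normalized by the holomorphic automorphism
\[
(x,w,\zeta)\longmapsto(\lambda x,\ \lambda^{1/2}w,\ \lambda^{-1}\zeta).
\]
The group $L\rtimes\Z$ so obtained acts freely and properly discontinuously. The quotient $Z$ is a compact complex threefold, since it is a bundle of real four-tori over the torus $\C^*/\langle\lambda^{1/2}\rangle$.

The map $(x,w)\mapsto(x,w,z_1+iz_2)=(x,w,x+iw^2)$ is holomorphic and induces an immersion $X\to Z$. Suppose that two points of $X_1^{\lambda^2}=\{1<|w|<\lambda^{1/2}\}$ have the same image. Then they have the same $w$, and the difference $\xi$ of their $x$-coordinates satisfies $(\xi,\xi)\in L$. This forces $\xi\in\Z[i]$, so the points coincide. Thus a strip of $X$ embeds in the compact threefold $Z$.
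\end{example}

\section{Extension of Burns' theorem}\label{sburns}

Once the end is filled in, we can follow the method of Napier and Ramachandran \cite[\S4]{NR}. It rests on three known results.

\begin{enumerate}
\item[(A)] (Lempert \cite{Le}.) A relatively compact open subset of a reduced Stein space with isolated singularities is biholomorphic to an open subset of an affine algebraic variety.
\item[(B)] (The $L^2$ Morse inequality of Nadel--Tsuji \cite{NT}, in the form of \cite[\S3.3]{MM}.) Let $(N',\om')$ be a complete Hermitian surface, K\"ahler outside a compact set. Let $L$ be a Hermitian holomorphic line bundle whose curvature is at least $\om'$ outside a compact set. Then
\[
\liminf_{k\to\infty}k^{-2}\dim H^0(N',K_{N'}\otimes L^k)\geqslant\frac12\int_{N'(\leqslant1)}c_1(L)^2,
\]
where $N'(\leqslant1)$ is the set on which the curvature is non-degenerate with at most one negative eigenvalue.
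\item[(C)] (Siegel's lemma; \cite{An}, \cite[\S3.4]{MM}.) On a connected surface containing a non-empty relatively compact open set with strongly pseudoconcave boundary, $\dim H^0(L^k)=O(k^2)$ for every holomorphic line bundle $L$.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{volume}]
By Theorem \ref{main} with $Z=N$, the end $X$ has a normal Stein completion $\widehat X$. After increasing $d$ we may assume that it is a regular value. Fix $d'\in(d,a)$. By (A), $(\widehat X\sm X)\cup X_{d'}$ is an open subset of an affine surface in some $\C^m$. Let $P$ be a desingularization of the projective closure of this surface which leaves its regular part unchanged. Let $P'\subset P$ be the complement of the preimage of $(\widehat X\sm X)\cup\{\varphi\leqslant d\}$.

Every component of $P'$ meets the divisor at infinity. Otherwise the Euclidean norm $\norm z^2$ of $\C^m$ would attain a maximum on its closure. This cannot happen at an interior point, nor, by \eqref{levi}, at a point of $\{\varphi=d\}$.

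Glue $P'$ to $N\sm\{\varphi\geqslant d'\}$ along $X_d^{d'}$, and call the resulting surface $N'$. Since $N$ is connected, every component of $N'$ contains a component of $P'$. So $N'$ has finitely many components. The part of $P$ where $\norm z>R$, including the divisor at infinity, has strongly pseudoconcave boundary for large generic $R$, and it meets all of them. By (C), $\dim H^0(N',K_{N'}^k)=O(k^2)$.

The complement of $N\sm\{\varphi\geqslant d\}$ in $N'$ is compact. Hence $N'$ has a complete Hermitian metric equal to $\om$ on $N\sm\{\varphi\geqslant d\}$. On this set the induced metric on $K_{N'}$ has curvature $-\Ric\om\geqslant\om$. By (B), there are constants $C_1>0$ and $C_2$ such that
\[
C_1\vol\big(N\sm\{\varphi\geqslant d\}\big)-C_2\leqslant\liminf_{k\to\infty}k^{-2}\dim H^0(N',K_{N'}^{k+1})<\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{burns}]
Let $M$ be the compact component. It is a strongly pseudoconvex boundary component of $(\overline{\B}{}^2\sm\Lambda)/\Gamma$, so a collar of $M$ carries a strictly plurisubharmonic defining function. Apply Corollary \ref{volume} to $N=\B^2/\Gamma$ with its K\"ahler--Einstein metric. We find that the complement of every collar of $M$ has finite volume.

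Every neighbourhood of a point of the ideal boundary has infinite volume, so $M$ is the whole ideal boundary. The convex core of $N$ is disjoint from some collar of $M$. Hence its $1$-neighbourhood has finite volume, and its thick part is compact. This is one of the equivalent definitions of geometric finiteness \cite{Bo}.
\end{proof}

\end{document}
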